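\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\setlist[enumerate]{leftmargin=2em}
\setlist[itemize]{leftmargin=1.5em}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\nb}{\nabla}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfB}{\mathbf B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

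\begin{document}

\title{Partial regularity of relaxed 2D magnetic fields of arbitrary Morse topology via an index bound for the pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the energy minimizers in the two-dimensional magnetic relaxation problem of Arnold and Moffatt are smooth outside a closed set of area zero. The prescribed field may have any Morse flux function on any smooth bounded simply connected domain; no smallness, symmetry or convexity is assumed. Every local minimizer of the energy with the prescribed topology is a weak steady Euler flow. Off a closed null set of field lines it is $C^\infty$ and is the image of the prescribed field under a smooth area-preserving map. Apart from finitely many critical lines, a field line is singular exactly when it carries a magnetic null, and the Maxwell stress is continuous off countably many lines. We also show that every minimizing sequence of smooth rearrangements has a subsequence converging strongly to such a field. The main tool is a bound for the pressure gradient that comes from counting the turns of the field lines.
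\end{abstract}

\section{Introduction}

A perfectly conducting plasma can lose energy, but it cannot cut or rejoin its magnetic field lines. When it comes to rest, it should therefore be left with a field whose energy is as low as its topology allows. Since the work of Syrovatskii \cite{Sy} and Parker \cite{Pa}, such fields have been expected to be smooth except along sheets of electric current, and these sheets are a standard ingredient in theories of solar flares and coronal heating.

A simple model of the process is the non-resistive MHD system with velocity damping,
\begin{equation}\label{mhd}
\left\{
\begin{aligned}
&\rd_t\bfv+\bfv+(\bfv\cdot\nb)\bfv-(\bfB\cdot\nb)\bfB-\nb p=0,\\
&\rd_t\bfB+(\bfv\cdot\nb)\bfB-(\bfB\cdot\nb)\bfv=0,\\
&\dv\bfv=\dv\bfB=0.
\end{aligned}
\right.
\end{equation}
We pose it in a smooth, bounded, simply connected domain $\Omega\subset\R^2$, with both fields tangent to $\rd\Omega$. Its states of rest are the solutions of the steady Euler equations
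\begin{equation}\label{euler}
\dv(B\otimes B)+\nb p=0,\qquad \dv B=0 .
\end{equation}

\subsection{Partial dissipation and frozen field lines}

Along a classical solution of \eqref{mhd}, the total energy $\frac12\int|\bfv|^2+|\bfB|^2$ decreases at the rate $\int|\bfv|^2$. The magnetic field is not dissipated directly. If $\bfB(0)=B_0=\nb^\perp\psi_0$, then $\bfB(t)=\nb^\perp(\psi_0\circ\Phi_t^{-1})$, where $\Phi_t$ is the flow of $\bfv$. Hence the energy never falls below
\begin{equation}\label{arnold}
E_*=\inf_\Phi\ \frac12\int_\Omega|\nb(\psi_0\circ\Phi^{-1})|^2\,dx,
\end{equation}
where $\Phi$ runs over the smooth diffeomorphisms of $\overline\Omega$ that preserve area and orientation. The same is true if the damping is replaced by viscosity.

\subsection{Magnetic relaxation conjecture}

Arnold \cite{Ar} and Moffatt \cite{Mo} proposed this loss of energy as a way to obtain steady Euler flows of any prescribed topology. Their proposal has a dynamical part, the convergence of solutions as $t\to\infty$, which is stated as a conjecture by Jo, Kim and Lee \cite{JKL}. It also has a static part, which describes the relaxed state and does not depend on the mechanism of dissipation.

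\begin{conjecture}\label{conj}
Whatever the topology of $B_0$, the minimization \eqref{arnold} produces a steady Euler flow with that topology, which is smooth except on an exceptional set of field lines.
\end{conjecture}

Some exceptional set must be allowed. If $\Omega$ is a disc and $\psi_0$ has one critical point, the minimizer is radial \cite{Ar,AK}. With a saddle, a smooth minimizer need not exist; see \cite[Example 2.8]{IK}.

The difficulty is in the smoothness. Formally a minimizer solves $\Delta\psi=H'(\psi)$ on each family of closed field lines. However, $H$ is the multiplier of infinitely many area constraints, and it is determined by averages of $|\nb\psi|^2$ over level curves. This is a case of Grad's adiabatic equation \cite{GHS}. A priori $H$ is only integrable, and the right-hand side has the same order as the left. The topological constraint also rules out ordinary variations of $\psi$. Finally, the equation degenerates where the field vanishes, and the constraints do not prevent new zeros from forming along a minimizing sequence.

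\subsection{Previous work}

The dynamical results with frozen topology are mostly perturbative. For \eqref{mhd} on $\R^2$ near a constant field, global existence and decay were proved by Wu, Wu and Xu \cite{WWX}, and the assumptions were weakened in \cite{JKL}. For Moffatt's relaxation equation, see Beekie, Friedlander and Vicol \cite{BFV} and Mohammadkhani and Nguyen \cite{MN}. Ciampa and Luc\`a \cite{CL} constructed families of solutions that relax to any given small smooth equilibrium. Constantin and Pasqualotto \cite{CP} obtained equilibria from large data by a regularization that does not preserve the topology. In three dimensions there are obstructions to smooth equilibria of a given topology \cite{EP}, while topology-preserving convex integration yields H\"older continuous weak solutions \cite{EPP}.

For the related problem in which the vorticity is rearranged, see Choffrut and \v Sver\'ak \cite{CS} and Nadirashvili \cite{Na}. The work closest to ours is that of Laurence and Stredulinsky \cite{LS}, who minimized the energy of planar fields under a weak form of the topological constraint. Our class of competitors is in the same spirit, and we claim no novelty for the existence of minimizers in it. We know of no earlier theorem that gives, for a general topology, smoothness of a minimizer on any open set.

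\subsection{Summary of main result}

\begin{itemize}
\item \textbf{Smoothness off a closed null set.} We prove Conjecture~\ref{conj} in two dimensions for Morse flux functions, with an exceptional set that is closed and has area zero. The regularity theorem covers all local minimizers.
\item \textbf{Singularities require nulls.} Away from the finitely many critical field lines, a field line is singular only if the field vanishes somewhere on it. The field strength can jump only across countably many lines.
\item \textbf{No loss in the weak formulation.} The minimum in the weak class equals \eqref{arnold}. Thus the theorem describes the limits of all minimizing sequences of smooth rearrangements.
\end{itemize}

\subsection{Main result}

Let $\psi_0\in C^\infty(\overline\Omega)$ be a Morse function with $\psi_0=0$ and $\nb\psi_0\ne0$ on $\rd\Omega$. Collapsing each component of each level set to a point gives a map $u_0:\overline\Omega\to\Gamma$ onto a finite tree, the Reeb graph of $\psi_0$. Its vertices are the \emph{root} $u_0(\rd\Omega)$, the \emph{leaves}, which come from extrema, and the \emph{branch points}, which come from saddles. We measure length on $\Gamma$ by $|d\psi_0|$, and we let $\mu=(u_0)_\#dx$.

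For $q\in\Gamma$ and an edge $e$, let $q_e$ be the length of the part of $e$ that lies on the path from the root to $q$. These coordinates embed $\Gamma$ in a Euclidean space, with the root at the origin. There are signs $\sigma_e$ such that $\psi_0=\sum_e\sigma_e(u_0)_e$.

\begin{definition}
Let $\cM$ be the set of maps $u\in C(\overline\Omega;\Gamma)\cap H^1_0(\Omega)$ whose nonempty fibers are connected. The field and the energy of $u$ are
\[
B=\nb^\perp\sum_e\sigma_eu_e,\qquad E(u)=\frac12\int_\Omega|B|^2\,dx .
\]
Let $\cA=\{u\in\cM:u_\#dx=\mu\}$. We call $u\in\cA$ a \emph{relaxed state} if it minimizes $E$ on an $L^2$ neighbourhood of itself in $\cA$, and a \emph{ground state} if it minimizes $E$ on $\cA$.
\end{definition}

The fibers of $u$ play the role of field lines. Membership in $\cA$ says that they are nested like those of $B_0$, with the same fluxes and areas between them. The class $\cA$ contains the orbit $\cO=\{u_0\circ\Phi^{-1}\}$, with $\Phi$ as in \eqref{arnold}. A \emph{null} of $B$ is a point such that $|B|$ has essential infimum zero on each of its neighbourhoods.

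\begin{maintheorem}\label{thm1}
The field $B$ of any relaxed state $u$ is a weak solution of \eqref{euler} in $\Omega$. There is a compact set $S\subset\Gamma$ of length zero, containing the vertices, such that the following holds with $\Sigma=u^{-1}(S)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $\Sigma$ is compact and has area zero. On $\Omega\setminus\Sigma$ the field $B$ is $C^\infty$ and does not vanish. Moreover $B=\Phi_*B_0$ there, for a smooth area-preserving diffeomorphism $\Phi:\Omega\setminus u_0^{-1}(S)\to\Omega\setminus\Sigma$.
\item A fiber that does not lie over a vertex belongs to $\Sigma$ if and only if it contains a null of $B$.
\item Away from the fibers over the vertices, $B$ and $p$ are locally bounded, $p\in H^1_{\rm loc}$ and $|B|^2\in BV_{\rm loc}$. The tensor $B\otimes B$ is continuous at every point outside a countable union of fibers.
\end{enumerate}
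\end{maintheorem}

\begin{maintheorem}\label{thm2}
Every relaxed state is a strong $H^1$ limit of elements of $\cO$, and $\min_\cA E=E_*$. Every sequence in $\cO$ whose energy tends to $E_*$ has a subsequence converging uniformly and strongly in $H^1$ to a ground state.
\end{maintheorem}

\begin{remark}
The proof of Theorem~\ref{thm1} has three parts.
\begin{enumerate}
\item \emph{An index bound.} A smooth solution $B=|B|e^{i\theta}$ of \eqref{euler} satisfies $\nb p=-|B|^2\nb^\perp\theta$. So $|\nb p|^2/|B|^2$ is the Jacobian of $(p,\theta)$, and its integrals can be computed from winding numbers. We justify this for penalized minimizers, whose Hopf differential is a Sobolev function. In the limit, $p$ is locally bounded and has at most countably many discontinuities.
\item \emph{An action comparison.} The area constraints make the mechanical action of a field line continuous in its label. Together with the lower semicontinuity of perimeter, this bounds $|B|$ below near almost every field line.
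\item \emph{Renormalization.} Where $|B|$ is bounded below, dividing the stress by $|B|^2$ gives a uniformly elliptic system for $(p,\theta)$. The prescribed periods of the field lines then determine $H$ and close a bootstrap.
\end{enumerate}
The equation for $\theta$ was used for classical flows by Hamel and Nadirashvili \cite{HN}. The density $|B|^2|\nb\theta|^2$ appears in the work of Sternberg and Zumbrun \cite{SZ} and of Gui, Xie and Xu \cite{GXX}; see \cite{GLXX} for pressure estimates for flows that are already in $H^1_{\rm loc}$. The use of the Hopf differential when only inner variations are available is familiar from geometric function theory, for instance \cite{IKO}.
\end{remark}

\begin{remark}
(i) Theorem~\ref{thm2} applies to classical solutions of \eqref{mhd} with $\bfB(0)=B_0$. Once the total energy is close to $E_*$, the velocity stays small and $\bfB$ stays close in $L^2$ to the set of ground state fields, for as long as the solution exists. If the energy tends to $E_*$, every limit point of $\bfB(t)$ is a strong limit described by Theorem~\ref{thm1}.

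(ii) We do not prove that an arbitrary solution of \eqref{mhd} converges. We also leave open whether $S$ is finite, and how $B$ behaves at the fibers over the vertices.
\end{remark}

\subsection{Organization of paper}

Section~2 treats level sets, compactness, the first variation and the pressure estimates. Section~3 proves Theorem~\ref{thm1}. The Appendix deduces Theorem~\ref{thm2} from it.

\section{Preliminaries}

We identify $\R^2$ with $\mathbb C$, so that $\nb^\perp=i\nb$, and we write $\rd=\frac12(\rd_1-i\rd_2)$. Then
\begin{equation}\label{complex}
\dv\big(B\otimes B-\tfrac12|B|^2I\big)=\rd(B^2).
\end{equation}
Discs are denoted by $D_r$. Edges are open, and an edge $e$ is identified with an interval by its coordinate $t=q_e$. On each edge $\mu=T(t)\,dt$, where $T$ is the period of the corresponding orbit of $B_0$. The function $T$ is smooth and positive, and the Morse lemma gives
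\begin{equation}\label{period}
T\asymp\log(2+1/d),
\end{equation}
where $d$ is the distance to the branch points measured by $\mu$ (and $d=1$ if there are none).

We extend maps $v\in\cM$ by the root value to the sphere $\R^2\cup\{\infty\}$. Since the fibers are connected and $\Gamma$ is a tree, the preimage of any connected set is connected. At almost every point at most one $\nb v_e$ is nonzero, so $|B|=|\nb v|$. The following lemma is essentially known; compare \cite{ABC}.

\begin{lemma}\label{lem_level}
Let $v\in\cM$ have field $B$, and let $e$ be an edge. For almost every $t\in e\cap v(\overline\Omega)$, the fiber $\gamma_t=v^{-1}(t)$ is a rectifiable Jordan curve with interior $\{v_e>t\}$ and inner normal $\nb v_e/|\nb v_e|$. For Borel functions $Z\ge0$,
\begin{equation}\label{coarea}
\int_e\oint_{\gamma_t}Z\,ds\,dt=\int_{v^{-1}(e)}Z|B|\,dx .
\end{equation}
If $Z\in H^1_{\rm loc}(v^{-1}(e))$, then on almost every $\gamma_t$ it agrees almost everywhere with an absolutely continuous function whose derivative is the tangential part of $\nb Z$.
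\end{lemma}

\begin{proof}
The coarea formula \cite{MSZ} gives \eqref{coarea} and identifies the normal. Almost every fiber is thus a continuum of finite length, and so is locally connected. Only countably many disjoint planar sets can contain a triod, that is, three arcs joined at a common endpoint \cite{Moore}. A locally connected continuum without a triod is a point, an arc or a Jordan curve. Since $\gamma_t$ separates $\{v_e>t\}$ from $\{v_e<t\}$, it is a Jordan curve. Finally, if smooth functions converge to $Z$ in $H^1_{\rm loc}$, then by \eqref{coarea} a subsequence converges in $W^{1,1}(\gamma_t)$ for almost every $t$.
\end{proof}

\subsection{Compactness and first variation}

\begin{lemma}\label{lem_compact}
If $v_n\in\cM$ have bounded energy and $(v_n)_\#dx\to\mu$ weakly, then a subsequence converges uniformly and weakly in $H^1$ to an element of $\cA$. In particular, ground states exist.
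\end{lemma}

\begin{proof}
Fix a center and a small $r$. By the Courant--Lebesgue lemma, there is $r'\in(r,\sqrt r)$ such that $v_n(\rd D_{r'})$ has diameter at most $C|\log r|^{-1/2}$. Let $y\in D_{r'}$, and suppose that $v_n(y)$ lies in a component $\Gamma'$ of $\Gamma\setminus v_n(\rd D_{r'})$. The preimage of $\Gamma'$ is connected and misses the circle, so
\begin{equation}\label{trap}
v_n^{-1}(\Gamma')\subset D_{r'} .
\end{equation}
For each $\eta>0$ and all large $n$, the preimage of any segment of length $\eta$ has area at least $c(\eta)>0$. So if $r$ is small, $v_n(y)$ is within $\eta$ of $v_n(\rd D_{r'})$. This proves equicontinuity.

Let $v$ be a uniform limit, and let $\eta_n$ be the uniform distance from $v_n$ to $v$ in the tree. A fiber $v^{-1}(q)$ is the Hausdorff limit of the connected sets $\{\dist(v_n,q)\le\eta_n\}$. Hence it is connected, and $v\in\cA$.
\end{proof}

In the rest of Sections 2 and 3 we fix a relaxed state $u$ and an edge $e$. The set $\Omega_e=u^{-1}(e)$ is open and connected, and on it we write $u$ for $u_e$. We denote by $\langle Z\rangle(t)$ the conditional mean of $Z$ given $u=t$, with respect to area. Set
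\[
K=\langle|B|^2\rangle,\qquad G'=KT'/T,\qquad H=K+G,\qquad p=H(u)-\tfrac12|B|^2 ,
\]
where $G$ is any primitive. Then $G$ is continuous on $e$, $H\in L^1_{\rm loc}(e)$, and
\begin{equation}\label{virial}
H=2\langle p\rangle-G .
\end{equation}

\begin{proposition}\label{prop_EL}
We have $\int_\Omega B\otimes B:\nb\xi\,dx=0$ for every smooth divergence-free field $\xi$ tangent to $\rd\Omega$. In $\Omega_e$, equation \eqref{euler} holds with the function $p$ just defined.
\end{proposition}

\begin{proof}
Let $\Phi_s$ be the flow of a smooth field $\xi$ tangent to $\rd\Omega$. A change of variables gives
\begin{equation}\label{inner}
\frac{d}{ds}\Big|_{s=0}E(u\circ\Phi_s)=\int\big(\tfrac12|B|^2I-B\otimes B\big):\nb\xi\,dx .
\end{equation}
If $\dv\xi=0$, then $u\circ\Phi_s\in\cA$, and the first claim follows.

Now let $\xi\in C^\infty_c(\Omega_e)$, and put $V(t)=\int_{\Omega_e\cap\{u<t\}}\dv\xi\,dx$. This is a Lipschitz function with compact support in $e$. The distribution of $u\circ\Phi_s$ has density $T\langle\det D\Phi_{-s}\rangle=T-sV'+O(s^2)$. The increasing map $f_s$ of $e$ that carries this distribution to $\mu$ is the identity near the ends of $e$, and
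\[
f_s(t)=t-sV/T+O(s^2)\quad\text{in }W^{1,\infty}.
\]
Since $f_s\circ u\circ\Phi_s\in\cA$, the right-hand side of \eqref{inner} equals
\[
\int_eKT\,(V/T)'\,dt=\int_e(K+G)V'\,dt=\int H(u)\dv\xi\,dx. \qedhere
\]
\end{proof}

\subsection{Pressure estimates}

\begin{proposition}\label{prop_p}
The following statements hold in $\Omega_e$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functions $p$, $H(u)$ and $B$ are locally bounded, and $|\nb p|\le k|B|$ for some $k\in L^2_{\rm loc}$.
\item The function $p$ has a representative that is continuous at all but countably many points.
\item Let $a<b$ in $e$. If $p$ takes its values in a compact interval $I$ almost everywhere near $u^{-1}(\{a,b\})$, then it does so almost everywhere in $\{a<u<b\}$.
\end{enumerate}
\end{proposition}

For the proof we replace the area constraints by finitely many penalized moments.

\begin{lemma}\label{lem_approx}
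There are maps $u_n\in\cM$ converging to $u$ uniformly and in $H^1$, Lipschitz functions $H_n$ on $\Gamma$, numbers $\eps_n\to0$ and domains $\Omega_n$ with the following properties. The domain $\Omega_n$ is $\Omega$ with one closed disc removed for each leaf, and it contains any given compact subset of $\Omega_e$ when $n$ is large. The map $u_n$ sends these discs to the leaves of the subtree $\Gamma_n=u_n(\overline\Omega)$. If $B_n$ is the field of $u_n$ and $W_n=B_n^2$, then in $\Omega_n$
\begin{equation}\label{hopf}
\rd W_n=-\nb\big(H_n(u_n)\big)-F_n,\qquad F_n\cdot B_n=0,\qquad|F_n|\le\eps_n|B_n| .
\end{equation}
Finally, $W_n$ is smooth up to the boundary near $\rd\Omega_n$, and $\overline{W_n}\,dz^2$ is real along $\rd\Omega_n$.
\end{lemma}

\begin{proof}
Choose Lipschitz functions $h_1,h_2,\dots$ that are dense in $C(\Gamma)$ and locally constant near the vertices. Obtain $\Gamma_n$ by cutting off a segment of length at most $1/n$ at each leaf, so short that $h_1,\dots,h_n$ are constant near its closure. In the preimage of each segment under $u$, choose a closed disc. This defines $\Omega_n$. Take $\zeta_n\in C_c(\Omega_n;[0,1])$ with $\zeta_n\to1$ in $L^1(\Omega)$. For a large fixed $L$, minimize
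\[
E(v)+\frac L2\int\zeta_n|v-u|^2\,dx+n\sum_{j\le n}\Big(\int_\Omega h_j(v)\,dx-\int h_j\,d\mu\Big)^2
\]
over the maps $v\in\cM$ into $\Gamma_n$ that send each disc to the corresponding leaf of $\Gamma_n$.

A minimizer $u_n$ exists by the proof of Lemma~\ref{lem_compact}. Indeed, each component of $\Gamma_n\setminus v(\rd D_{r'})$ contains a leaf or the root, so \eqref{trap} is impossible for small $r$. The retraction of $u$ onto $\Gamma_n$ is a competitor whose last term vanishes, so the minimum is at most $E(u)+o(1)$. Hence $(u_n)_\#dx\to\mu$. By Lemma~\ref{lem_compact}, a subsequence converges to some $u_\infty\in\cA$ with
\[
E(u_\infty)+\tfrac L2\|u_\infty-u\|_{L^2}^2\le E(u).
\]
For large $L$, local minimality forces $u_\infty=u$. Then $E(u_n)\to E(u)$, so the convergence is strong.

Flows tangent to $\rd\Omega_n$ preserve the class of competitors. By \eqref{inner} and \eqref{complex}, they give \eqref{hopf}. Here $H_n$ is a linear combination of $h_1,\dots,h_n$, and
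\[
F_n=L\zeta_n\sum_{e'}(u_n-u)_{e'}\nb(u_n)_{e'},\qquad \eps_n=L\|u_n-u\|_{L^\infty}.
\]
Near $\rd\Omega_n$, the function $H_n(u_n)$ is locally constant and $\zeta_n=0$. So the Dirichlet integral alone is stationary there, and this property is conformally invariant. Flatten the boundary by a conformal map. The Hopf differential $\overline{W_n}\,dz^2$ becomes $\varphi\,dz^2$, where $\varphi\in L^1$ and $\operatorname{Re}\int\varphi\,\bar\rd\xi=0$ for all test fields $\xi$ that are real on the real axis. The extension $\varphi(\bar z)=\overline{\varphi(z)}$ is then weakly holomorphic. This proves the last assertion.
\end{proof}

Put $p_n=H_n(u_n)-\frac12|B_n|^2$. Where $W_n\ne0$, write $W_n=|W_n|e^{2i\theta_n}$. We shall see that $W_n$ is a continuous Sobolev function, so $d\theta_n$ is well defined there. We set $d\theta_n=0$ where $W_n=0$, and define
\[
k_n=|B_n||\nb\theta_n|,\qquad J_n\,dx=dp_n\wedge d\theta_n .
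\]

\begin{lemma}\label{lem_index}
We have $p_n\in H^1(\Omega_n)\cap C(\overline{\Omega_n})$, $k_n\in L^2(\Omega_n)$, and
\begin{equation}\label{pointwise}
|\nb p_n|\le|B_n|(k_n+\eps_n),\qquad k_n^2\le2J_n+\eps_n^2,\qquad|J_n|\le2k_n^2+\eps_n^2 .
\end{equation}
Let $f$ be bounded, Lipschitz and nondecreasing. Then, with $C$ independent of $n$ and $f$,
\begin{equation}\label{index}
\int_{\Omega_n}f'(p_n)k_n^2\,dx\le C\osc f+\eps_n^2\int_{\Omega_n}f'(p_n)\,dx .
\end{equation}
If $\chi$ is Lipschitz with compact support in an edge of $\Gamma_n$, then
\begin{equation}\label{index0}
\int_{\Omega_n}d\big(\chi(u_n)f(p_n)\big)\wedge d\theta_n=0 .
\end{equation}
Finally, let $D\Subset\Omega_n$ be a disc. Outside the interval $p_n(\rd D)$, the measure $(p_n)_\#(J_n1_D\,dx)$ has a density with values in $\pi\mathbb Z$.
\end{lemma}

\begin{proof}
We drop the index $n$ from the functions.

\emph{Step 1: regularity of $W$.} By \eqref{hopf}, $|\rd W|\le C_n|W|^{1/2}$. Elliptic regularity gives $W\in H^1_{\rm loc}$, and then $W\in W^{1,q}$ for all finite $q$. Next,
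\[
|\nb W|^2=4|\rd W|^2-2\det DW .
\]
In polar coordinates on the target, $(r^2+\eta)^{-1/2}$ times the area form is the differential of the smooth form $(\sqrt{r^2+\eta}-\sqrt\eta)\,d\vartheta$, whose norm is at most one. By Stokes' theorem, $\int(|W|^2+\eta)^{-1/2}\det DW$ is bounded independently of $\eta$. Hence
\begin{equation}\label{sqrtW}
\int_{\{W\ne0\}}|\nb W|^2/|W|\,dx<\infty .
\end{equation}
In particular $|B|\in H^1$ and $k\in L^2$.

\emph{Step 2: the equation for $p$.} Near a point where $W\ne0$, let $b=|B|e^{i\theta}$ be a continuous square root of $W$. Then $b=\pm B$ almost everywhere, and $\rd W=b(\dv b+i\operatorname{curl}b)$. The right-hand side of \eqref{hopf} is perpendicular to $b$, so $\dv b=0$. For a divergence-free field, $\dv(b\otimes b)=|b|^2\nb^\perp\theta$. Therefore
\[
\nb p+|B|^2\nb^\perp\theta+F=0,\qquad J=k^2+F\cdot\nb^\perp\theta .
\]
Both identities also hold almost everywhere on $\{W=0\}$, and they give \eqref{pointwise}. Moreover, locally $b=\nb^\perp\phi$ with $\phi\in C^1$. Since $b\cdot\nb u=0$, the map $u$ is locally a function of $\phi$.

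\emph{Step 3: almost every fiber turns once.} By \eqref{coarea}, $\oint_{\gamma_t}|\nb|B||/|B|\,ds$ is finite for almost every $t$. Also $|B|$ is absolutely continuous and almost everywhere positive on $\gamma_t$. So $\log|B|$ has finite variation, and $W$ has no zero on $\gamma_t$. By Step 2, the Jordan curve $\gamma_t$ is then a regular $C^1$ curve tangent to $e^{i\theta}$. The theorem of turning tangents gives $\oint_{\gamma_t}d\theta=2\pi$ in the counterclockwise direction. By \eqref{coarea}, for any Lipschitz function $h$ on $\Gamma_n$,
\begin{equation}\label{turn}
\int_{\Omega_n}d(h(u))\wedge d\theta=-2\pi\sum_{e'}\int_{e'}h'\,dt ,
\end{equation}
where the sum is over the edges of $\Gamma_n$.

\emph{Step 4: the integral identities.} Let $\chi$ be Lipschitz on $\Gamma_n$, and set $Z=\chi(u)\big(f(p)-f(H(u))\big)$. Then $|Z|\le C_n|W|$, and we claim that
\begin{equation}\label{stokes}
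\int_{\Omega_n}dZ\wedge d\theta=\int_{\rd\Omega_n}Z\,d\theta .
\end{equation}
To see this, multiply $Z$ by a function of $|W|$ that vanishes for $|W|\le\eta$ and equals one for $|W|\ge2\eta$, and apply Stokes' theorem. The error is at most $C_n\int_{\{0<|W|<2\eta\}}|\nb W|^2/|W|$, which tends to zero by \eqref{sqrtW}.

Add \eqref{stokes} to \eqref{turn} with $h=\chi\,f\circ H$. If $\chi$ has compact support in an edge, we obtain \eqref{index0}. Now take $\chi=1$. Where $W\ne0$ on $\rd\Omega_n$, the form $d\theta$ is the curvature element, and the total absolute curvature of $\rd\Omega_n$ does not depend on $n$. Hence $|\int f'(p)J\,dx|\le C\osc f$. With \eqref{pointwise}, this gives \eqref{index}.

\emph{Step 5: quantization.} At a zero of $W$ we have $p=H(u)$. By Step 3 and the Lipschitz continuity of $H$, the compact set $p(\{W=0\})$ has measure zero. The measure $p_\#(J1_D\,dx)$ is absolutely continuous, because $\nb p=0$ almost everywhere on the preimage of a null set.

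Take a compact interval disjoint from $p(\{W=0\})\cup p(\rd D)$, and a smooth function $g$ supported in its interior. Approximate $p$ and $W$ by smooth functions, uniformly and in $H^1$. For the approximations, the coarea formula gives
\[
\int_Dg(p)\,dp\wedge d\theta=\int g(s)\oint_{\{p=s\}\cap D}d\theta\ ds .
\]
The inner integral is $\pi$ times a winding number of $W$, and by Stokes' theorem it is the same for all regular values $s$ in the interval. In the limit, the density is a constant in $\pi\mathbb Z$ on that interval.
\end{proof}

We now pass to the limit. By Proposition~\ref{prop_EL} and \eqref{hopf}, in $\Omega_e\cap\Omega_n$
\[
\nb\big(H_n(u_n)-H(u)\big)=-\rd(B_n^2-B^2)-F_n ,
\]
and $B_n^2-B^2$ and $F_n$ tend to zero in $L^1$. By the weak $(1,1)$ bound for singular integrals and interior estimates for harmonic functions, $H_n(u_n)-H(u)-c_n\to0$ locally in measure, for some constants $c_n$. We subtract $c_n$ from $H_n$, which does not affect the two lemmas. Then $p_n\to p$ locally in measure in $\Omega_e$.

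The next lemma says that a peak of the pressure costs at least its height.

\begin{lemma}\label{lem_peak}
Let $D_{2r}\Subset\Omega_e$ and $r<r_n<2r$. Suppose that $p_n\le s_0$ on $\rd D_{r_n}$ for large $n$, and that $s_0<s_1<\esssup_{D_r}p$. Then
\[
s_1-s_0\le\liminf_{n\to\infty}\int_{D_{2r}\cap\{s_0<p_n<s_1\}}k_n^2\,dx .
\]
The same holds with $-p_n$ and $-p$ in place of $p_n$ and $p$.
\end{lemma}

\begin{proof}
Let $A_n\subset(s_0,s_1)$ be the set where the density of $(p_n)_\#(J_n1_{D_{r_n}}dx)$ vanishes, and let $f_n(s)=|A_n\cap(-\infty,s)|$. The integral of $J_n$ over $D_{r_n}\cap\{p_n\in A_n\}$ is zero. So \eqref{pointwise} gives $\|\nb f_n(p_n)\|_{L^1(D_{r_n})}\le C\eps_n$. The function $f_n(p_n)$ vanishes on $\rd D_{r_n}$. It equals $|A_n|$ on $D_r\cap\{p_n>s_1\}$, a set whose area is bounded below. Hence $|A_n|\to0$ by Poincar\'e's inequality. On the rest of $(s_0,s_1)$ the density has modulus at least $\pi$, and the last inequality in \eqref{pointwise} finishes the proof. The argument is symmetric in the sign of $p$.
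\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_p}]
Let $\Lambda(s)=\operatorname{sign}(s)\log(1+|s|)$. By \eqref{index} with $f'=(\Lambda')^2$, the measures $\Lambda'(p_n)^2k_n^2\,dx$ have bounded mass. We may assume that they converge weakly to a finite measure $\lambda$. By \eqref{pointwise}, $\nb\Lambda(p_n)=|B_n|Z_n$ with $Z_n$ bounded in $L^2$. Hence $\Lambda(p_n)\to\Lambda(p)$ in $L^1_{\rm loc}(\Omega_e)$, and
\begin{equation}\label{Lambda}
\nb\Lambda(p)=|B|Z,\qquad Z\in L^2 .
\end{equation}
Let $D_{2r}\Subset\Omega_e$, and let $c_r$ be the mean of $\Lambda(p)$ on it. By Poincar\'e's inequality and Fubini's theorem, there are $r_n\in(r,2r)$ with
\begin{equation}\label{circle}
\limsup_{n\to\infty}\ \sup_{\rd D_{r_n}}|\Lambda(p_n)-c_r|\le Cr^{-1}\|B\|_{L^2(D_{2r})}\,\lambda(\overline{D_{2r}})^{1/2}.
\end{equation}

\emph{Step 1: $p$ is locally bounded off a finite set.} Suppose that $p$ is essentially unbounded near each of $N$ points, and take disjoint discs $D_{2r}$ around them. By \eqref{circle}, $|p_n|\le s_0$ on all the corresponding circles, for some $s_0$ and all large $n$. Lemma~\ref{lem_peak} and \eqref{index} give
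\[
N\le\liminf_{n\to\infty}\int_{\{s_0<|p_n|<s_0+1\}}k_n^2\,dx\le C .
\]

\emph{Step 2: proof of} (c). Choose small intervals $I_a$ and $I_b$ around $a$ and $b$, such that $p\in I$ near the closures of their preimages. By \eqref{virial}, $H(u)\le L'-1$ there for some $L'$. Fix $\eta>0$. Let $g$ be a Lipschitz function with values in $[0,1]$ that equals $0$ within distance $\eta$ of $I$ and equals $1$ at distance at least $2\eta$.

Near those preimages, the sets $\{g(p_n)>0\}$ and $\{H_n(u_n)>L'\}$ have area tending to zero. On $\{0<g(p_n)<1\}\cap\{H_n(u_n)\le L'\}$, the field $B_n$ is uniformly bounded, and $k_n$ is bounded in $L^2$ by \eqref{index}. So \eqref{coarea} and \eqref{pointwise} give, for $\gamma_t^n=u_n^{-1}(t)$,
\[
\int_{I_a\cap\{H_n>L'\}}\oint_{\gamma^n_t}ds\,dt+\int_{I_a\cap\{H_n\le L'\}}\oint_{\gamma^n_t}\big(g(p_n)+|\nb g(p_n)|\big)\,ds\,dt\to0 .
\]
The curves $\gamma_t^n$ enclose a fixed area, so their lengths are bounded below. For large $n$ there is therefore a set of levels $t\in I_a$ of positive measure for which $g(p_n)<1$ on all of $\gamma^n_t$. The same is true in $I_b$.

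Choose a Lipschitz function $\chi_n:e\to[0,1]$ with compact support, equal to one between $I_a$ and $I_b$, whose derivative vanishes off these levels. Let $f$ be as in Lemma~\ref{lem_index}, vanishing exactly within distance $2\eta$ of $I$. Then $f(p_n)\nb\chi_n(u_n)=0$, so \eqref{index0} reads $\int\chi_n(u_n)f'(p_n)J_n\,dx=0$. By \eqref{pointwise}, the compactly supported function $\chi_n(u_n)f(p_n)$ has gradient $O(\eps_n)$ in $L^1$, so it tends to zero in $L^1$. Thus $f(p)=0$ between the two intervals. Letting $\eta\to0$ proves (c).

\emph{Step 3: proof of} (a). Apply (c) to levels near the ends of $e$ whose fibers avoid the finite set of Step 1. This shows that $p$ is locally bounded. Then so is $H$, by \eqref{virial}, and so is $|B|^2=2(H(u)-p)$. The gradient bound follows from \eqref{Lambda}.

\emph{Step 4: proof of} (b). Since $p$ and $B$ are locally bounded, \eqref{circle} and Lemma~\ref{lem_peak} bound the essential oscillation of $p$ on a small disc $D_r$ by
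\[
C\lambda(\overline{D_{2r}})^{1/2}+C\lambda(\overline{D_{2r}}).
\]
This tends to zero with $r$, unless the center is one of the countably many atoms of $\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}: Regularity}

From now on $p$ denotes the upper semicontinuous representative $p(x)=\lim_{r\to0}\esssup_{D_r(x)}p$. It is continuous off a countable set. For $t\in e$, let
\[
\gamma_t=u^{-1}(t),\qquad M(t)=\max_{\gamma_t}p .
\]
We call $t$ \emph{regular} if $u$ is smooth and $\nb u\ne0$ near $\gamma_t$. By \eqref{coarea} and Proposition~\ref{prop_p}(a), the length of $\gamma_t$ is locally essentially bounded in $t$. We begin with the region where the field is bounded below.

\begin{proposition}\label{prop_local}
Suppose that $|B|\ge c>0$ almost everywhere near a point of $\Omega_e$. Then near that point $B=\pm|B|e^{i\theta}$, where $\theta$ and $p$ are H\"older continuous $H^1$ functions and
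\begin{equation}\label{CR}
\nb p=-|B|^2\nb^\perp\theta .
\end{equation}
There is a bi-Lipschitz chart $(x_1,\phi)$ onto a rectangle in which $u=g(\phi)$ with $|g'|=1$ almost everywhere. The level curves of $\phi$ are $C^1$ and tangent to $e^{i\theta}$.
\end{proposition}

\begin{proof}
Let $H^j$ be mollifications of $H$. Since $\mu$ is absolutely continuous, $H^j(u)\to H(u)$ boundedly and almost everywhere. For smooth $\beta$, the function $\beta(H^j(u)-p)$ is in $H^1\cap L^\infty$. Moreover $B\cdot\nb H^j(u)=0$ and $\dv(B\otimes B)=-\nb p\in L^2$. The product rule and the limit $j\to\infty$ give
\[
\dv\big(\beta(\tfrac12|B|^2)\,B\otimes B\big)=-\beta(\tfrac12|B|^2)\nb p-\beta'(\tfrac12|B|^2)\,(B\cdot\nb p)\,B .
\]
Take $\beta(y)=1/(2y)$ for $y\ge c^2/2$, and let $m=B/|B|$. By \eqref{complex}, the identity becomes
\[
\rd(m^2)=m^2\,\overline{\nb p}/|B|^2\in L^2 .
\]
So $m^2\in H^1_{\rm loc}$, and locally $m^2=e^{2i\theta}$ with $\theta\in H^1$ by the lifting theorem \cite{BZ}. Substituting this gives \eqref{CR}. Hence
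\begin{equation}\label{elliptic}
\dv(|B|^2\nb\theta)=0,\qquad\dv(|B|^{-2}\nb p)=0 ,
\end{equation}
and both functions are H\"older continuous by De Giorgi's theorem.

Next take $\beta(y)=\sqrt{2y}$ for $y\ge c^2/2$, and apply the product rule to $\beta(H^j(u)-p)e^{i\theta}$. In the limit, \eqref{CR} gives
\[
\dv(|B|e^{i\theta})=-|B|^{-1}e^{i\theta}\cdot\nb p+|B|\,(ie^{i\theta})\cdot\nb\theta=0 .
\]
So $|B|e^{i\theta}=\nb^\perp\phi$ with $\phi$ Lipschitz. After a rotation $|\theta|<\pi/4$, and then $(x_1,\phi)$ is a bi-Lipschitz chart. The level curves of $\phi$ are graphs with the continuous slope $\tan\theta$. Since $\nb u=\pm\nb\phi$, the map $u$ has the stated form.
\end{proof}

\begin{proposition}\label{prop_smooth}
If $\gamma_{t_0}$ contains no null of $B$, then $t_0$ is regular.
\end{proposition}

\begin{proof}
By compactness, $|B|\ge c$ on $u^{-1}(I)$ for an open interval $I\ni t_0$. Consider a chart from Proposition~\ref{prop_local}. The function $g$ is not constant on any interval. So if it takes a value $t\in I$ at $N$ points, it takes all nearby values on one side of $t$ at least $N-1$ times. The bound on the lengths of the fibers then bounds $N$. Hence each $\gamma_t$, $t\in I$, is a compact connected $C^1$ curve tangent to $e^{i\theta}$, that is, a $C^1$ Jordan curve.

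Choose smooth coordinates $(\sigma,y)\in S^1\times(-1,1)$ near $\gamma_{t_0}$ with $\rd_y$ transverse to $e^{i\theta}$, and shrink $I$. Each $\gamma_t$ covers the circle of $\sigma$. Being simple, it is a graph $y=Y(\sigma,t)$. So $u$ is monotone in $y$, and $|\rd_yu|$ is bounded below. It follows that $Y$ is Lipschitz and that the sign in $B=\pm|B|e^{i\theta}$ is locally constant.

By \eqref{coarea}, for almost every $t\in I$ we have $H(t)\ge M(t)+c^2/2$ and
\begin{equation}\label{implicit}
\Theta(t,H(t))=T(t),\qquad\text{where}\quad\Theta(t,h)=\oint_{\gamma_t}\frac{ds}{\sqrt{2(h-p)}} .
\end{equation}
Here $ds/d\sigma$ is a smooth function of the position and of $\theta$, and $\rd_h\Theta<0$. Suppose that $p$, $\theta$, $u$ and $Y$ are locally $C^{j,\alpha}$, as they are for $j=0$. Then $\Theta$ is $C^{j,\alpha}$ in $t$ and smooth in $h$, so \eqref{implicit} gives $H\in C^{j,\alpha}$. Hence
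\[
B=\pm\sqrt{2(H(u)-p)}\,e^{i\theta}\in C^{j,\alpha},
\]
and $u,Y\in C^{j+1,\alpha}$. Schauder estimates for \eqref{elliptic} give $p,\theta\in C^{j+1,\alpha}$. By induction $u$ is smooth.
\end{proof}

We next produce the lower bound on $|B|$. For a weight $\rho\ge0$, let $P_\rho(t)$ be the integral of $\rho$ over the reduced boundary of $\{u_e>t\}$. These sets depend continuously on $t$ in $L^1$, because fibers have area zero. So $P_\rho$ is lower semicontinuous whenever $\rho$ is.

\begin{proposition}\label{prop_action}
Let $t_0\in e$, $h>M(t_0)$, and $\rho=\sqrt{2(h-p)}$ near $\gamma_{t_0}$. If
\begin{equation}\label{criterion}
P_\rho(t_0)\ge\big(h-G(t_0)\big)T(t_0),
\end{equation}
then $t_0$ is regular. Moreover, almost every $t_0\in e$ is regular.
\end{proposition}

\begin{proof}
For almost every $t$, the fiber $\gamma_t$ avoids the discontinuities of $p$. On it, $H(t)-p$ is absolutely continuous and equals $\frac12|B|^2>0$ almost everywhere. By \eqref{coarea} and Proposition~\ref{prop_p}(a), $\oint_{\gamma_t}|\nb p|/|B|^2\,ds$ is finite for almost every $t$. Hence $\log(H(t)-p)$ has finite variation on $\gamma_t$, and
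\begin{equation}\label{sard}
H(t)>M(t)\quad\text{for almost every }t .
\end{equation}
In particular $B\ne0$ almost everywhere in $\Omega_e$. With $d\tau=ds/|B|$, formula \eqref{coarea} now gives $\oint_{\gamma_t}d\tau=T$ and $\oint_{\gamma_t}|B|^2d\tau=(H-G)T$. On $\gamma_t$ we have $|B|^2-\rho^2=2(H(t)-h)$. Therefore, for almost every $t$ near $t_0$,
\begin{equation}\label{action}
\frac12\oint_{\gamma_t}(|B|-\rho)^2\,d\tau=\big(h-G(t)\big)T(t)-P_\rho(t).
\end{equation}
The weight $\rho$ is lower semicontinuous. So \eqref{criterion} implies that the right-hand side has upper limit at most zero as $t\to t_0$. The left-hand side is at least $c|H(t)-h|^2$, because $B$ and $\rho$ are bounded. Thus $H$ has the essential limit $h$ at $t_0$. Since $h>M(t_0)$, the function $|B|^2=2(H(u)-p)$ is bounded below near $\gamma_{t_0}$, and Proposition~\ref{prop_smooth} applies.

For almost every $t_0$ we may take $h=H(t_0)$, by \eqref{sard}. Then $\rho=|B|$ on $\gamma_{t_0}$, and \eqref{criterion} holds with equality.
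\end{proof}

It remains to control $H$ across the singular levels. Let $R\subset e$ be the open set of regular levels.

\begin{proposition}\label{prop_end}
Let $t_0\in e$ be an endpoint of a component of $R$. If $H(t)\to h$ as $t\to t_0$ within this component, then $h\le M(t_0)$.
\end{proposition}

\begin{proof}
Suppose that $h>M(t_0)$. We shall verify \eqref{criterion}, which contradicts $t_0\notin R$. The two sides are treated alike, so assume that the component lies to the right of $t_0$. Then $|B|\ge c$ on $\{t_0<u\le t_1\}$ for some $t_1$.

Parametrize the curves $\gamma_t(\sigma)$, $t_0<t\le t_1$, by the flow of $\nb u/|\nb u|^2$. By \eqref{CR}, the derivative of this field along $\gamma_t$ is at most $Ck$. Hence
\begin{equation}\label{normalflow}
|\rd_t\gamma_t|\le1/c,\qquad|\rd_t\rd_\sigma\gamma_t|\le Ck|\rd_\sigma\gamma_t| .
\end{equation}
Since $k\in L^2_{\rm loc}$, the curves converge uniformly and in $W^{1,1}$ as $t\downarrow t_0$. The limit is a nonconstant closed curve $\gamma$ in the fiber over $t_0$. The weight $\rho$ is bounded and continuous off a countable set, so $P_\rho(t)\to\int_\gamma\rho\,ds$. The left-hand side of \eqref{action} tends to zero, and therefore
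\[
\int_\gamma\rho\,ds=\big(h-G(t_0)\big)T(t_0).
\]
If $\gamma$ is simple when parametrized by arclength, its interior is $\{u_e>t_0\}$ up to a null set, and \eqref{criterion} follows. So it suffices to prove that $\gamma$ is simple.

First, $\gamma$ has no short closed subarc. Suppose that it has one of small length $\ell>0$. Let $\ell(t)$ be the length of the corresponding arc of $\gamma_t$, and let $\kappa(t)$ be the integral of $k$ over that arc. We work on the interval $t_0<t<t_0+c\ell/16$. By \eqref{normalflow} and the Cauchy--Schwarz inequality,
\[
|\ell'(t)|\le C\kappa(t),\qquad\int\kappa\,dt\le o(1)\big(\ell\sup_t\ell(t)\big)^{1/2}\quad\text{as }\ell\to0 .
\]
So $\ell/2\le\ell(t)\le2\ell$ throughout, and $\kappa(t)=o(1)$ for some $t$. For this $t$ the arc has small total curvature, so its endpoints are at least $\ell/4$ apart. But they coincide at $t_0$, so by \eqref{normalflow} they are at most $\ell/8$ apart. This is a contradiction.

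Now suppose that a point $x=\gamma(\sigma_1)=\gamma(\sigma_2)$ splits $\gamma$ into two nonconstant loops. Each loop has a shortest nonconstant closed subarc, which is a Jordan curve. The two flow lines from $x$ with parameters $\sigma_1$ and $\sigma_2$, together with an arc of $\gamma_{t_1}$, form a Jordan curve that meets the fiber only at $x$. The two loops lie on opposite sides of it, so they meet only at $x$. Thus the fiber contains two Jordan curves with at most one common point. Since it has empty interior, its complement has at least three components. But that complement consists of the two connected sets $\{u_e>t_0\}$ and $\{u_e<t_0\}$. Hence $\gamma$ is simple.
\end{proof}

\begin{proposition}\label{prop_BV}
We have $H\in BV_{\rm loc}(e)$.
\end{proposition}

\begin{proof}
We work on a compact subinterval of $e$. On $u^{-1}(R)$, equation \eqref{euler} says that $\Delta u=H'(u)$. With $\mathbf n=\nb u/|\nb u|$, the divergence theorem gives
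\[
T'(t)=\oint_{\gamma_t}\dv\Big(\frac{\mathbf n}{|B|}\Big)d\tau=\oint_{\gamma_t}\frac{2|B|\dv\mathbf n-H'(t)}{|B|^2}\,d\tau .
\]
Let $y=1/|B|$, $A=\oint y^2d\tau$ and $Q=\oint k^2d\tau$. By \eqref{CR}, $|B||\dv\mathbf n|\le k$ and $|dy/d\tau|\le ky$. Therefore
\[
\oint ky^2\,d\tau\le(AQ)^{1/2}\max y,\qquad\max y^2\le A/T+2(AQ)^{1/2}\max y .
\]
It follows that $\oint ky^2d\tau\le CA(1+Q)$. Also $A$ is bounded below, because $B$ is bounded. Hence $|H'|\le C(1+Q)$ on $R$. Since $\int Q\,dt=\int k^2dx$, we conclude that $H'$ is integrable over $R$.

By Proposition~\ref{prop_p}(c), $M(t)\le\max(M(a),M(b))$ whenever $a<t<b$. So $M$ first decreases and then increases, and it has finite pointwise variation. On each component of $R$, the positive function $H-M$ has limits at the endpoints. By Proposition~\ref{prop_end}, its limit at an endpoint $t_0$ is at most the jump of $M$ at $t_0$ from the side of that component. Extend $H-M$ by zero outside $R$. Summing over the components, we see that its variation is finite. Since $R$ has full measure, $H=M+(H-M)1_R$ almost everywhere, and the claim follows.
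\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The field is a weak solution by Proposition~\ref{prop_EL}. Let $S$ consist of the vertices and of the levels that are not regular. It is compact, and it has length zero by Proposition~\ref{prop_action}. So $|\Sigma|=\mu(S)=0$. Over each component of $\Gamma\setminus S$, both $B$ and $B_0$ are smooth Hamiltonian fields on an annulus. Their orbits are closed and have the same period $T$ at each level. Matching action-angle coordinates gives $\Phi$, and (i) follows. Statement (ii) is Proposition~\ref{prop_smooth}, the converse being immediate.

The first assertions of (iii) are in Proposition~\ref{prop_p}. By Proposition~\ref{prop_BV} and the bound on the lengths of the fibers, $H(u)$ is locally of bounded variation. Hence so is $|B|^2=2(H(u)-p)$. Finally, discard the countably many fibers that lie over a vertex, lie over a jump of $H$, or contain a discontinuity of $p$. At each remaining point $|B|$ is continuous. If its value there is zero, then $B\otimes B$ is continuous there too. If the value is positive, the same follows from Proposition~\ref{prop_local}.
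\end{proof}

\section{Appendix}

To prove Theorem~\ref{thm2}, we keep the field lines of a relaxed state outside a neighbourhood of $\Sigma$ and replace them inside it. The neighbourhood has small area but an uncontrolled shape, and the new lines must fill it without using much energy.

\subsection{Reduction to bi-Lipschitz deformations}

Let $X$ be an orientation-preserving bi-Lipschitz homeomorphism of $\overline\Omega$. Let $f_X$ be the homeomorphism of $\Gamma$ that fixes the vertices and for which
\[
u_X=f_X\circ u_0\circ X^{-1}
\]
has a distribution proportional to $\mu$ on each edge. Put $c_e=\mu(e)-|u_X^{-1}(e)|$. We call $X$ \emph{balanced} if all $c_e$ vanish, and then $u_X\in\cA$.

Small defects $c_e$ can be removed as follows. Fix smooth functions $\zeta_e$ of integral one supported in $u_X^{-1}(e)$. Moser's construction gives a diffeomorphism $\Psi$ of $\overline\Omega$ with Jacobian $1+\sum c_e\zeta_e$, which tends to the identity in $C^1$ as the $c_e$ tend to zero. Then $\Psi\circ X$ is balanced.

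\begin{lemma}\label{lem_soft}
If $X$ is balanced, then $u_X$ is a strong $H^1$ limit of elements of $\cO$.
\end{lemma}

\begin{proof}
On each edge, $f_X'$ is a constant multiple of $T\langle\det DX\rangle/(T\circ f_X)$, where the mean is now taken given $u_0$. By \eqref{period}, it is bounded in terms of the bi-Lipschitz constant of $X$. Also
\[
E(u_X)=\frac12\int f_X'(u_0)^2\,\frac{|DX\,B_0|^2}{\det DX}\,dx .
\]
So $u_{X_j}\to u_X$ in $H^1$ whenever $X_j\to X$ in $H^1$ with bounded bi-Lipschitz constants. We improve $X$ by approximations of this kind.

Sliding points along the fibers of $u_0$ does not change $u_X$, so we may assume that $X$ is the identity on $\rd\Omega$. Extend it by the identity, and conjugate it by diffeomorphisms that shrink $\Omega$ slightly. This makes it the identity outside a polygon contained in $\Omega$. By \cite[Theorem 1.2]{DP}, a bi-Lipschitz map of a polygon that is piecewise affine on the boundary is a limit, in the above sense, of finitely piecewise affine homeomorphisms with the same boundary values. These can be smoothed in arbitrarily small neighbourhoods of the edges where they are not smooth, with bounded constants \cite{MP}. So we may take $X$ smooth and equal to the identity near $\rd\Omega$.

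Next we make $\varrho=\det DX$ equal to one near the fibers over the vertices. In area coordinates centered at a critical point, precompose $X$ with the inverse of
\[
(x_1,x_2)\mapsto\Big(x_1,\int_0^{x_2}\varrho(x_1,y)\,dy\Big),
\]
interpolated to the identity in a disc of radius $\eta$. Then use the same formula along the remaining arcs of these fibers, in area coordinates in which the arc is $\{x_2=0\}$, and interpolate in a strip of width $\eta'\ll\eta$. By scaling, the constants stay bounded as $\eta'\to0$ and then as $\eta\to0$. Finally, balance the map as above.

Now $f_X$ is smooth and is the identity near the vertices. In action-angle coordinates over each edge, precompose $X$ with the map that moves the fibers by $f_X^{-1}$. The Jacobian then has mean one on each fiber, and a reparametrization of the angle makes it equal to one. Both changes are trivial near the ends of the edge. The result is a smooth area-preserving $\Phi$ with $u_X=u_0\circ\Phi^{-1}$.
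\end{proof}

\subsection{A filling lemma}

For a family of nested closed curves, let $a(x)$ be the area enclosed by the curve through $x$. If the curves are level curves of a function $z$, then $|\nb a|$ is $|\nb z|$ times the density of the distribution of $z$ on that family. In particular $|\nb u_X|=|\nb a|/T(u_X)$ for balanced $X$. Gradients of $a$ are always taken off the finitely many critical fibers.

\begin{lemma}\label{lem_fill}
Let $U$ be a smooth bounded domain with $\nu$ boundary curves, such that every component of its complement has area at least $|U|$. Let $w\in C(\overline U)\cap H^1_0(U)$ be nonnegative with maximum $\delta>0$. Suppose that for $0<t\le\delta$ the set $\{w\ge t\}$ is connected and $|\{w\le t\}|\le C_0t$. Suppose also that $\{w=\delta\}$ meets every path in $\overline U$ joining two boundary curves.

Let $U_0\subset\Omega$ be a domain bounded by $\nu$ closed orbits of $B_0$. Then there is an orientation-preserving bi-Lipschitz map of $\overline{U_0}$ onto $\overline U$, pairing the boundary curves in any prescribed way, such that the images of the orbits satisfy
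\[
\int_U|\nb a|^2\,dx\le C(C_0)\Big(\int_U|\nb w|^2\,dx+\delta^2\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: discretization.} A disc of radius $r$ centered on $\rd U$ contains a continuum of the complement of diameter at least $cr$ if $r^2\le|U|$. If $r^2>|U|$, the complement occupies a fixed fraction of the disc. So the capacity density condition holds with an absolute constant. By \cite{An}, so does Hardy's inequality $\int w^2/\dist(\cdot,\rd U)^2\le C\int|\nb w|^2$.

For small $h$, inscribe in $\rd U$ polygons with sides of length about $h$, and take the Delaunay triangulation of a net with spacing comparable to $h+\dist(\cdot,\rd U)$. After a $2$-bi-Lipschitz change of variables, we may thus assume that $U$ is a finite union of triangles $\Delta$ with angles bounded below and with diameters $r_\Delta\asymp h+\dist(\cdot,\rd U)$ on $\Delta$. All constants here are absolute. Let $w_\Delta=\max_\Delta w>0$. Then
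\begin{equation}\label{discrete}
\sum_{w_\Delta\le t}|\Delta|\le Ct,\qquad\sum_\Delta w_\Delta^2\le C\Big(\int|\nb w|^2+\delta^2\Big).
\end{equation}
The first bound is immediate. For the second, let $D_\Delta$ be the disc of radius $cr_\Delta$ around a maximum point of $w$ on $\Delta$. For small $c$ these discs have bounded overlap. So only boundedly many of them contain $\{w=\delta\}$, and those contribute $C\delta^2$. For each of the others, the connected set $\{w\ge w_\Delta\}$ meets every circle concentric with $D_\Delta$ and contained in it. The Sobolev inequality on these circles gives
\[
w_\Delta^2\le C\int_{D_\Delta}\big(|\nb w|^2+r_\Delta^{-2}w^2\big)\,dx .
\]
We sum and use Hardy's inequality.

\emph{Step 2: a ridge through all the triangles.} Draw the dual graph through the barycenters of the triangles and the midpoints of the interior edges. For each $t$, the triangles with $w_\Delta\ge t$ span a connected subgraph $\mathcal G_t$. For a subgraph $\mathcal R$, let $\mathcal R^*$ consist of all vertices of the triangulation and all edges not crossed by $\mathcal R$. Its components correspond to the faces of $\mathcal R$. The edges of $\mathcal G_\delta^*$ miss $\{w=\delta\}$, so different boundary curves lie in different components of $\mathcal G_\delta^*$.

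Start with $\mathcal R=\mathcal G_\delta$. As long as some face contains no boundary curve, delete an edge between that face and another one. Such an edge lies on a cycle, so $\mathcal R$ stays connected. We end with exactly $\nu$ faces, one for each boundary curve. Then add the remaining triangles in nonincreasing order of $w_\Delta$, joining each by a single edge to an earlier one. This is possible because each $\mathcal G_t$ is connected, and it creates no new face. In the final graph $\mathcal R$, the triangles with $w_\Delta\ge t$ still span a connected subgraph.

Define $z$ to be affine on each triangle of the barycentric subdivision, with the following values. At the barycenter of $\Delta$ it is $w_\Delta^{3/2}$. At the midpoint of an edge crossed by $\mathcal R$ it is the smaller of the two adjacent values. At all other vertices it is zero. Every point is joined to a barycenter by a segment on which $z$ does not decrease, and to a vertex of $\mathcal R^*$ by a segment on which $z$ does not increase. So for $0<t<\delta^{3/2}$ the set $\{z>t\}$ is connected, while $\{z<t\}$ has $\nu$ components, one for each boundary curve. If $t$ is not a vertex value, planarity shows that $\{z=t\}$ consists of exactly $\nu$ closed polygons, each bounding an annulus with one boundary curve.

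\emph{Step 3: the energy.} On $\Delta$ we have $|\nb z|\le Cw_\Delta^{3/2}/r_\Delta$. The distribution of $z|_\Delta$ is supported in $[0,w_\Delta^{3/2}]$ and has density at most $2|\Delta|w_\Delta^{-3/2}$. Summing dyadically with \eqref{discrete}, we find that the distribution of $z$ has density at most $Ct^{-1/3}$. For the level curves of $z$, therefore,
\[
\int_\Delta|\nb a|^2\,dx\le C\,\frac{w_\Delta^3}{r_\Delta^2}\cdot\frac{|\Delta|}{w_\Delta^{3/2}}\int_0^{w_\Delta^{3/2}}t^{-2/3}\,dt\le Cw_\Delta^2 .
\]
By \eqref{discrete}, the sum over $\Delta$ satisfies the required bound.

\emph{Step 4: the vertex values.} Let $t$ be one of the finitely many vertex values, and let $N_\eta=\{|z-t|\le\eta\}$ for small $\eta$. This set consists of $\nu$ polygonal annuli if $t<\delta^{3/2}$. If $t=\delta^{3/2}$, it is a polygonal domain with $\nu$ boundary curves. Cut $U_0$ along closed orbits into pieces that correspond to these sets and to the annuli between them. Fix a small $\eta_0$, and fill $N_{\eta_0}$ with any bi-Lipschitz image of the corresponding pieces. By \eqref{period}, $\int|\nb a|^2$ is finite for this filling.

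We now squeeze the filling. Subdivide the triangles along $\{z=t\}$. A point of $N_{\eta_0}$ has the form $(1-s)x'+sx''$ with $s\le1/2$, where $x'$ lies in the face of its triangle on which $z=t$ and $x''$ lies in the opposite face. Replacing $s$ by $\eps s$ maps $N_{\eta_0}$ onto $N_{\eps\eta_0}$. This map has Jacobian at most $C\eps$, and its inverse has derivative at most $C/\eps$. So it multiplies $|\nb a|$ by at most $C$, and $\int|\nb a|^2$ by at most $C\eps$.

Between the squeezed pieces we keep the level curves of $z$, which form bi-Lipschitz products there. The parametrizations of adjacent pieces are matched by sliding along the closed curves. For small $\eps$ we obtain the required map.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $u$ be a relaxed state and let $\delta$ be small. Around each vertex of $\Gamma$, choose a star with regular endpoints whose legs have $\mu$-measure between $2\delta$ and $4\delta$. By Theorem~\ref{thm1}, the rest of $S$ can be covered by finitely many further disjoint intervals with regular endpoints and total measure at most $\delta$. Each star or interval has a smooth preimage $U\subset\Omega$ under $u$, and a corresponding preimage $U_0$ under $u_0$.

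Put $\delta_U=\delta$ for a star and $\delta_U=|U|/4$ for an interval. Let $w$ be the $\mu$-distance from $u$ to $u(\rd U)$, truncated at $\delta_U$. Then Lemma~\ref{lem_fill} applies with $C_0$ independent of $\delta$. Outside the sets $U$ we keep the fibers of $u$, which fill smooth annuli. Gluing the pieces gives a bi-Lipschitz homeomorphism of $\overline\Omega$. Its defects $c_e$ come only from the stars at branch points, so they are $O(\delta)$. We balance it by a diffeomorphism $\Psi$, using functions $\zeta_e$ independent of $\delta$, and call the result $X$. As $\delta\to0$, we have $\Psi\to\mathrm{id}$ in $C^1$ and $u_X\to u$ uniformly.

The replacement changes the area between a retained fiber and an adjacent critical fiber by $O(\delta)$. The map $\Psi$ changes areas by a factor $1+o(1)$. With $d$ as in \eqref{period}, it follows that $d(u_X\circ\Psi)\le C\max(d(u),\delta)$ everywhere. Hence
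\[
T(u_X\circ\Psi)\ge cT^\delta,\qquad T^\delta:=\log\Big(2+\frac1{\max(d(u),\delta)}\Big).
\]
The function $T^\delta$ is comparable to a constant on each $U$. It is comparable to $T(u)$ outside the sets $U$, and also wherever $\nb w\ne0$, where $|\nb w|=T(u)|\nb u|$. So Lemma~\ref{lem_fill} gives
\[
\sum_U\int_{\Psi(U)}|\nb u_X|^2\,dx\le C\sum_U\Big(\int_U|\nb u|^2\,dx+\delta_U^2\Big)\to0 ,
\]
because the sets $U$ have total area $O(\delta)$. Outside these sets,
\[
|\nb u_X|\circ\Psi=(1+o(1))\,\frac{T(u)}{T(u_X\circ\Psi)}\,|\nb u| .
\]
The ratio is bounded there and tends to one almost everywhere. Hence $\limsup E(u_X)\le E(u)$, and $u_X\to u$ strongly in $H^1$. By Lemma~\ref{lem_soft}, $u$ lies in the strong closure of $\cO$.

Applying this to a ground state gives $\min_\cA E=E_*$. By Lemma~\ref{lem_compact}, a sequence in $\cO$ with energy tending to $E_*$ has a subsequence converging uniformly and weakly to a ground state. The energies converge, so the convergence is strong.
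\end{proof}

\end{document}
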